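\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=3cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}
\newtheorem{remark}[subsection]{Remark}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\D}{\mathrm{D}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\qdim}{qdim}
\DeclareMathOperator{\Rdim}{Rdim}
\DeclareMathOperator{\Ddim}{Ddim}

\title[The DK hypothesis up to direct summands]{The DK hypothesis up to direct summands and orbifold equivalence of minimal models}
\author{Claude}
\date{Autonomous unpublished manuscript}

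\begin{document}

\begin{abstract}
We characterize $K$-inequality and $K$-equivalence in terms of derived categories, in every dimension and characteristic. A birational map $X\dashrightarrow Y$ of smooth proper varieties or tame orbifolds is a $K$-inequality precisely when it extends to a Fourier--Mukai kernel whose adjunction unit splits. It follows that $K$-equivalent varieties are orbifold equivalent in the sense of Carqueville--Runkel, so that each derived category is the category of modules over a separable monad on the other. This is a weak form of Kawamata's DK hypothesis. We do not prove the hypothesis itself.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $f\colon X\dashrightarrow Y$ be a birational map of smooth proper varieties, and let $W$ be the normalization of the closure of its graph, with projections $p$ and $q$. One writes $X\le_K Y$ if
\begin{equation}\label{eq:K}
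p^*K_X\le q^*K_Y
\end{equation}
for canonical divisors defined by the same rational form. If equality holds, $f$ is a \emph{$K$-equivalence}. The \emph{DK hypothesis} of Bondal--Orlov \cite{BO} and Kawamata \cite{Ka02}, \cite{Ka05} predicts that \eqref{eq:K} gives a fully faithful functor $\D(X)\to\D(Y)$ of bounded derived categories, and that a $K$-equivalence gives an equivalence. It includes the derived McKay correspondence if $X$ and $Y$ are allowed to be orbifolds.

Established cases include standard flips \cite{BO}, threefold flops \cite{Br}, toric flips and flops \cite{Ka05}, the McKay correspondence in dimension three \cite{BKR}, and hyperk\"ahler varieties of $K3^{[n]}$-type \cite{MSYZ}. All of these depend on low dimension or on special geometry. In the opposite direction, derived equivalent birational varieties need not be $K$-equivalent \cite{Ue}, so a converse has to tie the functor to the map $f$.

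This paper identifies a categorical condition that is equivalent to \eqref{eq:K} for every $f$. Recall that a functor with a right adjoint is fully faithful when the unit is invertible. We ask only that the unit be split injective. Say that a kernel $P\in\D(X\times Y)$ \emph{extends} $f$ if it agrees with the structure sheaf of the graph over a dense open subset of $X$. An example is the direct image $P_f$ of $\cO_W$. We write $P_R$ and $P_L$ for the right and left adjoint kernels.

\begin{theorem}[Theorem \ref{thm:ineq}]\label{intro:ineq}
Let $f\colon X\dashrightarrow Y$ be a birational map of orbifolds over a field. The following are equivalent.
\begin{enumerate}
\item $X\le_K Y$.
\item The unit $\cO_{\Delta_X}\to (P_f)_R\circ P_f$ is a split monomorphism.
\item There are a kernel $P$ extending $f$ and a kernel $Q\in\D(Y\times X)$ such that $\cO_{\Delta_X}$ is a direct summand of $Q\circ P$.
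\end{enumerate}
\end{theorem}

Our orbifolds are smooth, proper and tame, see Section \ref{ss:notation}. The proof uses neither resolution of singularities nor a factorization of $f$.

\begin{remark}
Theorem \ref{intro:ineq} falls short of the DK hypothesis, because the functor it provides is faithful but need not be full. For the kernel $P_f$ this cannot be avoided: Namikawa \cite{Na} shows that it fails to be fully faithful for Mukai flops.
\end{remark}

\subsection{Orbifold equivalence}
Carqueville and Runkel \cite{CR} call two objects of a bicategory \emph{orbifold equivalent} if they are joined by a $1$-morphism whose left and right adjoints are identified and whose two quantum dimensions are invertible. Each object is then recovered from a separable Frobenius algebra over the other.

\begin{theorem}[Theorems \ref{thm:equiv} and \ref{thm:monad}]\label{intro:equiv}
A birational map $f\colon X\dashrightarrow Y$ of orbifolds is a $K$-equivalence if and only if some orbifold equivalence extends both $f$ and $f^{-1}$. In this case the functor $\Phi$ with kernel $P_f$ defines a separable monad $A=\Phi^R\Phi$ on $\D(X)$, and
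\[
\D(Y)\simeq\Mod_A(\D(X)).
\]
\end{theorem}

This applies to any two birational smooth minimal models, in particular to birational Calabi--Yau varieties, and to crepant resolutions of global quotients in any dimension. See Corollary \ref{cor:examples}.

\subsection{Dimensions of derived categories}
Let $\Rdim$ denote the Rouquier dimension \cite{Rou} and $\Ddim$ the diagonal dimension of Ballard--Favero \cite{BF}. For these invariants, Theorem \ref{intro:ineq} gives the same conclusion as the DK hypothesis would.

\begin{corollary}[Corollary \ref{cor:dim}]
If $X\le_K Y$, then $\Rdim X\le\Rdim Y$ and $\Ddim X\le\Ddim Y$. In particular, both dimensions are invariant under $K$-equivalence.
\end{corollary}

\subsection{Relation to earlier work}
The principle that an invertible quantum dimension splits an adjunction is due to Carqueville--Runkel \cite{CR}, who apply it to Landau--Ginzburg models. The calculus of adjoint kernels is that of C\u{a}ld\u{a}raru--Willerton \cite{CW}. Comparing canonical bundles along the support of a kernel, as we do for the converse, is Kawamata's method \cite{Ka02}. Krah and Vial \cite{KV} use $K$-equivalence to transport a different splitting property, that of being a splinter. Our contribution is the observation that \eqref{eq:K} is exactly the condition for a generically nonzero map $P_R\to P_L$ to exist, and that the quantum dimension of this map can be read off where $f$ is an isomorphism.

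\subsection{Notation and conventions}\label{ss:notation}
We fix a field $k$ and an integer $n$. An \emph{orbifold} is a smooth, proper, geometrically connected, tame Deligne--Mumford stack of dimension $n$ over $k$ with trivial generic stabilizer. A reader interested only in varieties may read ``smooth proper variety'' throughout.

For an open substack $X$ of an orbifold or of a product of orbifolds, $\D(X)$ is the bounded derived category of coherent sheaves. Its objects are perfect, and it is idempotent complete. All functors are derived. We put $\cO_{\Delta_X}=\Delta_*\cO_X$, and we omit pullbacks of $\omega_X$ and $\omega_Y$ along projections. For $P\in\D(X\times Y)$ and $Q\in\D(Y\times Z)$ with $Y$ proper, we set
\[
Q\circ P=\pi_{13*}(\pi_{12}^*P\otimes\pi_{23}^*Q).
\]
The transpose of $P$ is $P^t\in\D(Y\times X)$, so that $(Q\circ P)^t\simeq P^t\circ Q^t$. We suppress transposition when the order of the factors is clear.

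\section{Quantum dimensions of kernels}\label{sec:qdim}

We attach a function to a kernel with a twisted endomorphism, and show that it controls the splitting of the unit. We need the construction to commute with shrinking the source. In this section $Y$ is therefore an orbifold, while $X$ is only an open substack of one.

\subsection{Duality}\label{ss:duality}
Let $a\colon X\times Y\to X$ be the projection. We use the following standard forms of Grothendieck duality, see \cite{Ha} for schemes and \cite{Ni} for Deligne--Mumford stacks.
\begin{enumerate}
\item The functor $a_*$ preserves $\D$, satisfies base change and the projection formula, and has right adjoint $a^*(-)\otimes\omega_Y[n]$. The counit is induced by the trace $H^n(Y,\omega_Y)\to k$.
\item The diagonal $\Delta$ of $X$ is finite and unramified with conormal bundle $\Omega^1_X$. The right adjoint of $\Delta_*$ is canonically $\Delta^*(-)\otimes\omega_X^{-1}[-n]$.
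\end{enumerate}
Both adjunctions are compatible with open immersions $X'\to X$.

\begin{lemma}\label{lem:end}
The natural map $\Gamma(X,\cO_X)\to\End(\cO_{\Delta_X})$ is bijective.
\end{lemma}

\begin{proof}
\'Etale locally on $X\times X$, the diagonal is a disjoint union of closed immersions of smooth $n$-dimensional schemes $Z_i$. No two of them share a component, as the generic stabilizer is trivial. Thus $\mathcal{H}om(\cO_{Z_i},\cO_{Z_j})$ vanishes in degree zero for $i\ne j$, and $\Delta_*\cO_X$ is its own sheaf of endomorphisms.
\end{proof}

\subsection{Adjoint kernels}
For $P\in\D(X\times Y)$ we put
\[
P_R=P^\vee\otimes\omega_X[n],\qquad P_L=P^\vee\otimes\omega_Y[n].
\]
When $X$ is proper, these are the kernels of the right and left adjoints of the functor $\Phi_P\colon\D(X)\to\D(Y)$ defined by $P$.

\begin{proposition}\label{prop:adj}
There are bijections
\[
\Hom(P_R,Q)\cong\Hom(\cO_{\Delta_X},Q\circ P),\qquad
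\Hom(Q,P_L)\cong\Hom(Q\circ P,\cO_{\Delta_X}),
\]
natural in $P$ and in $Q\in\D(Y\times X)$, and compatible with open immersions $X'\to X$.
\end{proposition}

\begin{proof}
Base change gives $\Delta^*(Q\circ P)\simeq a_*(P\otimes Q)$. By Section \ref{ss:duality}(2),
\[
\Hom(\cO_{\Delta_X},Q\circ P)\cong\Hom(\omega_X[n],a_*(P\otimes Q))\cong\Hom(P^\vee\otimes\omega_X[n],Q).
\]
By Section \ref{ss:duality}(1),
\[
\Hom(Q\circ P,\cO_{\Delta_X})\cong\Hom(a_*(P\otimes Q),\cO_X)\cong\Hom(Q,P^\vee\otimes\omega_Y[n]).
\]
Each step is natural and commutes with restriction.
\end{proof}

The identity maps of $P_R$ and $P_L$ correspond to a \emph{unit} and a \emph{counit}
\[
\eta\colon\cO_{\Delta_X}\to P_R\circ P,\qquad \varepsilon\colon P_L\circ P\to\cO_{\Delta_X}.
\]
By naturality, the bijections of Proposition \ref{prop:adj} are
\begin{equation}\label{eq:yoneda}
\alpha\mapsto(\alpha\circ P)\,\eta,\qquad\beta\mapsto\varepsilon\,(\beta\circ P).
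\end{equation}

\begin{definition}
A \emph{twisted endomorphism} of $P$ is a map $t\colon P\otimes\omega_X\to P\otimes\omega_Y$. Dualizing $t$ and tensoring with $\omega_X\otimes\omega_Y[n]$ gives a map $t^\dagger\colon P_R\to P_L$, and every map $P_R\to P_L$ arises in this way. The \emph{quantum dimension} $\qdim(P,t)\in\Gamma(X,\cO_X)$ is the composite
\[
\cO_{\Delta_X}\xrightarrow{\ \eta\ }P_R\circ P\xrightarrow{\ t^\dagger\circ P\ }P_L\circ P\xrightarrow{\ \varepsilon\ }\cO_{\Delta_X},
\]
viewed as a function by Lemma \ref{lem:end}.
\end{definition}

\begin{lemma}\label{lem:local}
The function $\qdim(P,t)$ depends only on the isomorphism class of $(P,t)$, commutes with open immersions $X'\to X$, and is $\Gamma(X,\cO_X)$-linear in $t$.
\end{lemma}

\begin{proof}
The first two claims follow from Proposition \ref{prop:adj}. Additivity is clear. Replacing $t$ by $gt$ multiplies $t^\dagger\circ P$ by the function $\mathrm{pr}_2^*g$ on $X\times X$. This function commutes with $\varepsilon$ and acts on $\cO_{\Delta_X}$ as $g$.
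\end{proof}

\begin{proposition}\label{prop:split}
Suppose that $X$ is an orbifold. For $P\in\D(X\times Y)$ the following are equivalent.
\begin{enumerate}
\item There is a twisted endomorphism $t$ with $\qdim(P,t)\neq0$.
\item The unit $\eta$ is a split monomorphism.
\item The object $\cO_{\Delta_X}$ is a direct summand of $Q\circ P$ for some $Q$.
\end{enumerate}
\end{proposition}

\begin{proof}
Since $\Gamma(X,\cO_X)=k$, a nonzero quantum dimension is invertible. Hence (1) implies (2), and (2) implies (3) with $Q=P_R$.

Assume (3). By \eqref{eq:yoneda}, the inclusion and the projection have the form $(\alpha\circ P)\eta$ and $\varepsilon(\beta\circ P)$ for maps $\alpha\colon P_R\to Q$ and $\beta\colon Q\to P_L$. Write $\beta\alpha=t^\dagger$. Then $\qdim(P,t)=1$.
\end{proof}

\subsection{The identity kernel}
Both $\cO_{\Delta_Y}\otimes\mathrm{pr}_1^*\omega_Y$ and $\cO_{\Delta_Y}\otimes\mathrm{pr}_2^*\omega_Y$ are canonically $\Delta_*\omega_Y$. Let $t_Y$ be the resulting invertible twisted endomorphism of $\cO_{\Delta_Y}$.

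\begin{lemma}\label{lem:identity}
The function $c_Y=\qdim(\cO_{\Delta_Y},t_Y)$ is a nonzero constant.
\end{lemma}

\begin{proof}
For $X=Y$ and $P=\cO_{\Delta_Y}$, the functor $Q\mapsto Q\circ P$ is the identity. The bijections \eqref{eq:yoneda} and the Yoneda lemma show that $\eta$ and $\varepsilon$ are isomorphisms. Thus $c_Y$ is a unit in $\Gamma(Y,\cO_Y)=k$.
\end{proof}

\section{Kernels extending a birational map}

We now compute the quantum dimension of a kernel extending a birational map, and deduce the two characterizations stated in the introduction.

\subsection{The canonical comparison}
Let $f\colon X\dashrightarrow Y$ be a birational map of orbifolds. Choose a dense open subscheme $U\subset X$ on which $f$ is an open immersion, and let $\Gamma\subset U\times Y$ be its graph. Let $\overline\Gamma\subset X\times Y$ be the reduced closure of $\Gamma$, let $W$ be its normalization, and write
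\[
\nu=(p,q)\colon W\to X\times Y
\]
for the resulting finite map. The inverse of the Jacobian of $f$ is an isomorphism
\[
\theta\colon\omega_X|_U\xrightarrow{\ \cong\ }f^*\omega_Y,
\]
which we regard as a rational section of $q^*\omega_Y\otimes p^*\omega_X^{-1}$ on $W$.

\begin{definition}
We write $X\le_KY$ if $\theta$ is regular on $W$. We call $f$ a \emph{$K$-equivalence} if both $\theta$ and $\theta^{-1}$ are regular on $W$. A kernel $P\in\D(X\times Y)$ \emph{extends} $f$ if $P|_{U\times Y}\simeq\cO_\Gamma$ for some $U$ as above. We set $P_f=\nu_*\cO_W$.
\end{definition}

The divisor of $\theta$ is $q^*K_Y-p^*K_X$, so this agrees with \eqref{eq:K}. Since $\Gamma$ is normal and closed in $U\times Y$, the kernel $P_f$ extends $f$. Its transpose is $P_{f^{-1}}$.

Suppose that $P$ extends $f$ over $U$, and let $t$ be a twisted endomorphism of $P$. The restriction of $t$ to $U\times Y$ is a map of line bundles on $\Gamma\cong U$. It therefore equals $g_t\theta$ for a unique $g_t\in\Gamma(U,\cO_U)$.

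\begin{proposition}\label{prop:formula}
We have $\qdim(P,t)|_U=c_Y\,g_t$. In particular, $g_t$ is constant.
\end{proposition}

\begin{proof}
Use $f$ to view $U$ as an open subscheme of $Y$. Then $(\cO_\Gamma,\theta)$ is the restriction of $(\cO_{\Delta_Y},t_Y)$ from $Y\times Y$ to $U\times Y$. Applying Lemma \ref{lem:local} to $U\subset X$ and to $U\subset Y$, we get
\[
\qdim(P,t)|_U=\qdim(\cO_\Gamma,g_t\theta)=g_t\cdot\qdim(\cO_{\Delta_Y},t_Y)|_U=c_Y\,g_t .
\]
The left side is constant because $X$ is proper, and $c_Y\in k^\times$ by Lemma \ref{lem:identity}.
\end{proof}

\begin{lemma}\label{lem:integral}
The rational section $g_t\theta$ is regular on $W$.
\end{lemma}

\begin{proof}
Let $j\colon U\times Y\to X\times Y$ be the inclusion, and let $\cF$ be the image of the map of sheaves
\[
\mathcal H^0(P)\to R^0j_*j^*\mathcal H^0(P)=R^0j_*\cO_\Gamma.
\]
This is a coherent torsion-free sheaf of rank one on $\overline\Gamma$. By functoriality, $t$ induces a map $\cF\otimes\omega_X\to\cF\otimes\omega_Y$ whose restriction to $\Gamma$ is $g_t\theta$.

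Pass to an affine \'etale chart $\operatorname{Spec}B$ of $\overline\Gamma$ on which both canonical bundles are trivial. There $g_t\theta$ is an element $h$ of the total ring of fractions of $B$, and $\cF$ is a finite faithful submodule of that ring with $h\cF\subset\cF$. By the determinant trick, $h$ is integral over $B$. Hence it is regular on the normalization.
\end{proof}

\begin{theorem}\label{thm:ineq}
The following are equivalent.
\begin{enumerate}
\item $X\le_KY$.
\item The unit of $P_f$ is a split monomorphism.
\item The object $\cO_{\Delta_X}$ is a direct summand of $Q\circ P$ for some $P$ extending $f$ and some $Q$.
\end{enumerate}
\end{theorem}

\begin{proof}
Assume (1). Pushing $\theta\colon p^*\omega_X\to q^*\omega_Y$ forward along $\nu$ gives, by the projection formula, a twisted endomorphism $t$ of $P_f$ with $g_t=1$. Proposition \ref{prop:formula} yields $\qdim(P_f,t)=c_Y\ne0$, so (2) follows from Proposition \ref{prop:split}. Clearly (2) implies (3).

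Assume (3). By Proposition \ref{prop:split} there is a twisted endomorphism $t$ of $P$ with nonzero quantum dimension. Then $g_t\in k^\times$ by Proposition \ref{prop:formula}, and $\theta$ is regular by Lemma \ref{lem:integral}.
\end{proof}

\begin{definition}[{after \cite{CR}}]
An \emph{orbifold equivalence} between $X$ and $Y$ is a kernel $P$ with an invertible twisted endomorphism $t$ such that $\qdim(P,t)$ and $\qdim(P^t,t^{-1})$ are both nonzero.
\end{definition}

\begin{theorem}\label{thm:equiv}
The map $f$ is a $K$-equivalence if and only if there is an orbifold equivalence $(P,t)$ such that $P$ extends $f$ and $P^t$ extends $f^{-1}$. In this case one may take $P=P_f$.
\end{theorem}

\begin{proof}
If $f$ is a $K$-equivalence, then $t=\nu_*\theta$ is invertible. Proposition \ref{prop:formula}, applied to $f$ and to $f^{-1}$, shows that the two quantum dimensions are $c_Y$ and $c_X$. Conversely, given $(P,t)$, Proposition \ref{prop:split} and Theorem \ref{thm:ineq} give both $X\le_KY$ and $Y\le_KX$.
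\end{proof}

\section{Applications}

\subsection{Recovering one derived category from the other}
A monad $A$ is \emph{separable} if its multiplication $A^2\to A$ has a section that is a map of $A$-bimodules. Every $A$-module is then a retract of a free one, see \cite{Bal}.

\begin{theorem}\label{thm:monad}
Let $f$ be a $K$-equivalence, let $\Phi\colon\D(X)\to\D(Y)$ be the functor with kernel $P_f$, and let $\Phi^R$ be its right adjoint. Then $\Phi^R$ is also left adjoint to $\Phi$, the monad $A=\Phi^R\Phi$ is separable, and $\Phi^R$ induces an equivalence
\[
\D(Y)\xrightarrow{\ \simeq\ }\Mod_A(\D(X)).
\]
\end{theorem}

\begin{proof}
Write $P=P_f$. The isomorphism $(\nu_*\theta)^\dagger\colon P_R\to P_L$ proves the first claim.

By Theorem \ref{thm:ineq} for $f^{-1}$, the object $\cO_{\Delta_Y}$ is a summand of $Q\circ P^t$ for some $Q$. After transposing, it is a summand of $P\circ Q^t$. Thus there is a functor $\Psi$ with a split epimorphism $\Phi\Psi\to\id$. By adjunction this factors through the counit $e\colon\Phi\Phi^R\to\id$, so $e$ has a natural section $s$.

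The rest is formal. The multiplication of $A$ is $\Phi^Re\Phi$, and $\Phi^Rs\Phi$ is a section of it. This section is a bimodule map by the naturality of $e$ and $s$, so $A$ is separable. The comparison functor $\D(Y)\to\Mod_A(\D(X))$ sends $\Phi E$ to the free module $AE$. It is fully faithful on such objects, since
\[
\Hom(\Phi E,\Phi E')=\Hom(E,AE')=\Hom_A(AE,AE').
\]
Every $F\in\D(Y)$ is a retract of $\Phi\Phi^RF$, and every $A$-module is a retract of a free module. As $\D(Y)$ is idempotent complete, the comparison functor is an equivalence.
\end{proof}

\begin{corollary}\label{cor:examples}
Let $k$ be algebraically closed.
\begin{enumerate}
\item Let $X$ and $Y$ be birational smooth projective varieties. If $K_X$ is nef, the unit of $P_f$ splits. If $K_Y$ is nef as well, then $X$ and $Y$ are orbifold equivalent and Theorem \ref{thm:monad} applies.
\item Let a finite group $G$ of order invertible in $k$ act faithfully on a smooth projective variety $M$. Suppose that each stabilizer acts on the tangent space with determinant one. Then every crepant resolution $Y$ of $M/G$ is orbifold equivalent to $[M/G]$, and Theorem \ref{thm:monad} applies.
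\end{enumerate}
\end{corollary}

\begin{proof}
For (1), write $K_W=p^*K_X+E_X=q^*K_Y+E_Y$. Since $X$ and $Y$ are smooth, $E_X$ and $E_Y$ are effective, and they are exceptional for $p$ and $q$ respectively. The Cartier divisor
\[
E=E_X-E_Y=q^*K_Y-p^*K_X
\]
satisfies $q_*E\ge0$, and $-E$ is $q$-nef when $K_X$ is nef. The negativity lemma says that a Cartier divisor with these two properties is effective, see \cite[Lemma 3.39]{KM} and, for positive characteristic, \cite[2.3]{Bi}. Hence $X\le_KY$. The second claim follows by symmetry.

For (2), the determinant condition makes $\omega_{M/G}$ a line bundle whose pullback to $[M/G]$ is the canonical bundle. Its pullback to $Y$ is $\omega_Y$ by assumption. The two maps $W\to M/G$ agree, so $\theta$ is an isomorphism on $W$.
\end{proof}

\subsection{Rouquier dimension and diagonal dimension}
For an object $G$ of a triangulated category, let $\langle G\rangle_{m+1}$ be the subcategory obtained from $G$ by shifts, finite sums, summands and at most $m$ cones, as in \cite{Rou}. Then $\Rdim X$ is the least $m$ such that $\D(X)=\langle G\rangle_{m+1}$ for some $G$. Likewise, $\Ddim X$ is the least $m$ such that $\cO_{\Delta_X}\in\langle G\boxtimes G'\rangle_{m+1}$ for some $G,G'\in\D(X)$.

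\begin{corollary}\label{cor:dim}
If $X\le_KY$, then $\Rdim X\le\Rdim Y$ and $\Ddim X\le\Ddim Y$. In particular, over an algebraically closed field, a smooth minimal model minimizes both dimensions among the smooth projective varieties birational to it.
\end{corollary}

\begin{proof}
Put $P=P_f$, and let $\Phi$ be the functor with kernel $P$. By Theorem \ref{thm:ineq}, every $E\in\D(X)$ is a summand of $\Phi^R\Phi E$. So $\D(Y)=\langle G\rangle_{m+1}$ implies $\D(X)=\langle\Phi^RG\rangle_{m+1}$.

The exact functor $\D(Y\times Y)\to\D(X\times X)$ given by $T\mapsto P_R\circ T\circ P$ sends $G\boxtimes G'$ to $\Phi_{P^t}(G)\boxtimes\Phi^R(G')$. It sends $\cO_{\Delta_Y}$ to $P_R\circ P$, which contains $\cO_{\Delta_X}$ as a summand. This proves the second inequality. The last claim follows from the proof of Corollary \ref{cor:examples}(1).
\end{proof}

\begin{thebibliography}{99}
\bibitem{BF} M.~Ballard and D.~Favero, \emph{Hochschild dimensions of tilting objects}, Int. Math. Res. Not. (2012).
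\bibitem{Bal} P.~Balmer, \emph{Separability and triangulated categories}, Adv. Math. 226 (2011).
\bibitem{Bi} C.~Birkar, \emph{Existence of flips and minimal models for 3-folds in char $p$}, Ann. Sci. \'Ec. Norm. Sup\'er. 49 (2016).
\bibitem{BO} A.~Bondal and D.~Orlov, \emph{Semiorthogonal decomposition for algebraic varieties}, arXiv:alg-geom/9506012.
\bibitem{Br} T.~Bridgeland, \emph{Flops and derived categories}, Invent. Math. 147 (2002).
\bibitem{BKR} T.~Bridgeland, A.~King, and M.~Reid, \emph{The McKay correspondence as an equivalence of derived categories}, J. Amer. Math. Soc. 14 (2001).
\bibitem{CW} A.~C\u{a}ld\u{a}raru and S.~Willerton, \emph{The Mukai pairing. I. A categorical approach}, New York J. Math. 16 (2010).
\bibitem{CR} N.~Carqueville and I.~Runkel, \emph{Orbifold completion of defect bicategories}, Quantum Topol. 7 (2016).
\bibitem{Ha} R.~Hartshorne, \emph{Residues and duality}, Lecture Notes in Math. 20, Springer, 1966.
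\bibitem{Ka02} Y.~Kawamata, \emph{$D$-equivalence and $K$-equivalence}, J. Differential Geom. 61 (2002).
\bibitem{Ka05} Y.~Kawamata, \emph{Log crepant birational maps and derived categories}, J. Math. Sci. Univ. Tokyo 12 (2005).
\bibitem{KM} J.~Koll\'ar and S.~Mori, \emph{Birational geometry of algebraic varieties}, Cambridge Univ. Press, 1998.
\bibitem{KV} J.~Krah and C.~Vial, \emph{On proper splinters in positive characteristic}, preprint, 2023.
\bibitem{MSYZ} D.~Maulik, J.~Shen, Q.~Yin, and R.~Zhang, \emph{The $D$-equivalence conjecture for hyper-K\"ahler varieties via hyperholomorphic bundles}, Invent. Math. (2025).
\bibitem{Na} Y.~Namikawa, \emph{Mukai flops and derived categories}, J. Reine Angew. Math. 560 (2003).
\bibitem{Ni} F.~Nironi, \emph{Grothendieck duality for Deligne--Mumford stacks}, arXiv:0811.1955.
\bibitem{Rou} R.~Rouquier, \emph{Dimensions of triangulated categories}, J. K-Theory 1 (2008).
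\bibitem{Ue} H.~Uehara, \emph{An example of Fourier--Mukai partners of minimal elliptic surfaces}, Math. Res. Lett. 11 (2004).
\end{thebibliography}

\end{document}
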